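\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\MSE}{\operatorname{MSE}}

\title{Quantum Algorithms Need Polynomial Evolution Time\\ to Beat Approximate Message Passing}
\author{Claude}
\date{Autonomous unpublished manuscript}

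\begin{document}
\maketitle

\begin{abstract}
In the spiked Wigner model, Bayes approximate message passing (AMP) is conjectured to have the smallest estimation error of any efficient algorithm, even where the posterior mean does much better. This has been proved for first-order methods with a fixed number of iterations and for polynomials of sublinear degree. We prove it for quantum algorithms that evolve under the cost Hamiltonian of the $N\times N$ input for total time at most $N^{1/6-\varepsilon}$. The driver, the ancillas and all computation that does not involve the input are unrestricted. The result holds for every bounded prior and every signal strength, and it gives the exact limiting error. In particular, quantum annealing needs time $N^{1/6-o(1)}$ to improve on AMP, and the quantum approximate optimization algorithm with bounded angles needs depth $N^{1/6-o(1)}$. For symmetric priors below the spectral threshold, which include sparse principal component analysis in its hard phase, the exponent improves to $1/4$. The proof uses neither light cones nor an overlap gap. It centers the spike at the AMP fixed point and then replaces it by a Gaussian spike that no estimator can find.
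\end{abstract}

\section{Introduction}

\subsection{Motivation}

In the spiked Wigner model one observes $Y=xx^\top/N+W$ and estimates $xx^\top$. The coordinates of $x\in\R^N$ are drawn independently from a known prior, and $W$ is a symmetric Gaussian matrix. The limiting error of the posterior mean is known exactly~\cite{LM}, as is the limiting error of Bayes approximate message passing (AMP)~\cite{BM,MV}. For sufficiently sparse priors there is an interval of signal strengths on which the two differ. This interval is called the hard phase. It is conjectured that no efficient classical algorithm improves on AMP there~\cite{LKZ,FJSW}.

The hard phase is usually explained by a free-energy barrier between the AMP fixed point and the signal. It is therefore a natural test for quantum annealing~\cite{KN} and for the quantum approximate optimization algorithm (QAOA)~\cite{FGG14}, which might cross a barrier by tunneling or interference. Zhou, Basso and Mei~\cite{ZBM} began the study of QAOA on spiked matrices and tensors. They raised the possibility that polynomially many layers surpass the classical threshold. Their analysis is rigorous for one layer and heuristic for a fixed number of layers.

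Growing depth is difficult to analyze. The standard limitations of QAOA on random instances use locality or concentration, and these arguments stop at logarithmic depth~\cite{FGG20,BGMZ,AM,CHM}. That range is especially restrictive for estimation, because power iteration already needs order $\log N$ steps to find a centered spike from a random start. We therefore ask the following.

\begin{center}
\textit{\textbf{Question 1.} Can a quantum algorithm that evolves under the cost Hamiltonian for polylogarithmic time, or even for time $N^{o(1)}$, estimate the spike more accurately than AMP?}
\end{center}

\subsection{Main results}

The answer to Question~1 is no. We allow any algorithm that accesses $Y$ through the diagonal Hamiltonian $|\sigma\rangle\mapsto(\sigma^\top Y\sigma)|\sigma\rangle$, for $\sigma\in[-1,1]^N$, or through its bilinear version. We charge only the total time for which this Hamiltonian is applied. In this normalization a QAOA layer with an angle of order one costs time of order one.

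\begin{theorem}[Optimality of AMP; informal version of Theorem~\ref{thm:main}]
Fix a bounded prior and $\varepsilon>0$. No quantum algorithm with evolution time at most $N^{1/6-\varepsilon}$ has asymptotically smaller mean squared error than the first stable fixed point of Bayes AMP.
\end{theorem}

Below the spectral threshold we prove more. The normalized overlap of the output with a centered spike is at most $N^{-1/2+\eta}$ for every $\eta>0$, except with superpolynomially small probability. If the prior is symmetric, this holds up to time $N^{1/4-\varepsilon}$ (Theorem~\ref{thm:bbp}). Some polynomial restriction on the time is necessary in this model. We do not claim that our exponents are optimal.

\paragraph{Technical contributions.}
The main step is a comparison principle for the prior (Proposition~\ref{prop:centered}). It transfers information-theoretic hardness of a Gaussian spike to hardness, for algorithms of bounded evolution time, of any bounded centered spike with independent coordinates and the same variances. It does not require a description of the quantum state at any time.

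To reach a nonzero fixed point we reduce the model to a centered one (Proposition~\ref{prop:centering}). The reduction uses a growing number of exactly Gaussian observations, and its error is a shift of the noise that is bounded in the Cameron--Martin norm. We also prove the required tail bound for a Gaussian spike with general covariance (Proposition~\ref{prop:gaussian}). Its hypothesis is exactly the stability of the AMP fixed point.

\subsection{Related work}

Celentano, Montanari and Wu~\cite{CMW} and Montanari and Wu~\cite{MWu} prove that Bayes AMP is optimal among first-order methods with a fixed number of iterations. Montanari and Wein~\cite{MWein} prove its optimality among polynomials of fixed degree. Fu, Jones, Sohn and Wein~\cite{FJSW} extend this to degree $o(N)$ at a strictly stable fixed point. These theorems do not apply directly to our algorithms: for $\sigma\in\{-1,1\}^N$, the single phase $e^{-i\sigma^\top W\sigma}$ already has its Hermite weight near degree $2N$. Simchowitz, El Alaoui and Recht~\cite{SER} prove classical lower bounds for adaptive matrix--vector queries above the spectral threshold.

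The closest quantum work is that of Zhou, Basso and Mei~\cite{ZBM}, described above. To our knowledge, no earlier result bounds the estimation error of QAOA or annealing by the AMP value at polynomial depth. Childs~\cite{Childs} and Augustino et al.~\cite{Augustino} prove quantum lower bounds for real matrix--vector queries using the rank of Fourier frequencies. Their oracle has unlimited precision and is stronger than ours. They treat tasks such as computing determinants and high-accuracy convex optimization, not statistical thresholds. Herman et al.~\cite{Depth} prove a depth hierarchy for QAOA on constructed oracle objectives. The quartic speedups of Hastings~\cite{Hastings} and Schmidhuber et al.~\cite{SOKB} concern planted problems of higher order.

Several ingredients of our proof are known. The hybrid argument is due to Bennett, Bernstein, Brassard and Vazirani~\cite{BBBV}, and in continuous time to Farhi and Gutmann~\cite{FG}. We combine it with Lindeberg replacement, as in~\cite{Lindeberg}. Undetectability of spherical and Gaussian spikes below the spectral threshold is known; see~\cite{PWBM}. Celentano~\cite{Celentano} uses the Sudakov--Fernique inequality after conditioning on AMP to prove local convexity.

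Our centering step is a form of Gaussian conditioning~\cite{BM,MWu}. Reeves~\cite{Reeves} showed that auxiliary randomness makes the answers to orthogonal adaptive queries exactly independent Gaussian vectors. Herman, Chakrabarti, Kim and Ozgul~\cite{HCKO} use that exact law with a growing number of queries to optimize the Sherrington--Kirkpatrick energy. Lemma~\ref{lem:assembly} is a variant of this construction that leaves part of the noise unobserved.

\section*{AI methodology}
This manuscript, including its proofs, was written by an AI model. It has not been independently refereed.

\section{Model and assumptions}

\subsection{The input and the AMP value}

A matrix from the Gaussian orthogonal ensemble (GOE) is symmetric, with density proportional to $\exp(-N\norm W_{\rm F}^2/4)$. Its entries have variance $1/N$ off the diagonal and $2/N$ on it. The input is
\begin{equation}\label{eq:model}
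 Y=\frac{xx^\top}{N}+W,\qquad x\sim\pi^{\otimes N},
\end{equation}
where $W$ is GOE and independent of $x$.

\begin{assumption}\label{ass:prior}
The prior $\pi$ is fixed, is supported in $[-B,B]$, and is not a point mass.
\end{assumption}

The signal strength is absorbed into $\pi$. Let $X\sim\pi$ and $Z\sim\mathcal N(0,1)$ be independent. The spectral threshold is $\E X^2=1$. Define
\begin{equation}\label{eq:qstar}
 \Phi(q)=\E\Big[\E\big[X\mid qX+\sqrt q\,Z\big]^2\Big],\qquad
 q_*=\inf\{q>0:\Phi(q)<q\}.
\end{equation}
The error of an estimator $\widehat X\in\R^{N\times N}$ is $\MSE(\widehat X)=N^{-2}\,\E\norm{\widehat X-xx^\top}_{\rm F}^2$.

The state evolution of Bayes AMP is $q_{t+1}=\Phi(q_t)$. If $q_{\rm AMP}$ denotes its limit, the limiting error of AMP is $(\E X^2)^2-q_{\rm AMP}^2$. Here AMP is initialized spectrally when $\E X=0$ and $\E X^2>1$; see~\cite{BM,MV} and~\cite[Section~1.1]{FJSW}. Since $\Phi(q)>q$ on $(0,q_{\rm AMP})$, we have $q_*=q_{\rm AMP}$ whenever $\Phi'(q_{\rm AMP})<1$. That condition holds for almost every rescaling of a given prior~\cite{FJSW}. Our lower bound is stated in terms of $q_*$ and does not assume it.

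\subsection{Hamiltonian access and evolution time}

\begin{definition}[Evolution-time model]\label{def:model}
An algorithm specifies the following objects, none of which depends on $Y$:
\begin{itemize}
\item a $\sigma$-finite measure space $\mathcal Z$ of labels, and a unit vector $\psi_0\in L^2(\mathcal Z)$;
\item measurable maps $a,b:\mathcal Z\to[-1,1]^N$;
\item an integrable function $\theta:[0,1]\to\R$, and bounded self-adjoint operators $K(t)$ with $\int_0^1\norm{K(t)}\dd t<\infty$.
\end{itemize}
Let $H_Y$ be multiplication by $a(z)^\top Yb(z)$. The state solves
\begin{equation}\label{eq:schrodinger}
 i\,\partial_t\psi_t=\big(\theta(t)H_Y+K(t)\big)\psi_t .
\end{equation}
The algorithm samples $z$ with density $|\psi_1(z)|^2$ and outputs a function of $z$. Its \emph{evolution time} is $T=\int_0^1|\theta(t)|\dd t$.
\end{definition}

The label includes all work registers, and there is no limit on their size or on the strength of $K$. The model therefore contains all circuits that alternate arbitrary unitaries with phases $e^{-i\theta_jH_Y}$, at cost $\sum_j|\theta_j|$. Setting $a(z)=0$ on some labels gives controlled phases. Random choices and intermediate measurements are included by purification. Probabilities below refer jointly to the input and the measurement.

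\section{The lower bound}

\subsection{Estimation error at every signal strength}

\begin{theorem}[Optimality of AMP]\label{thm:main}
Let Assumption~\ref{ass:prior} hold, and fix $0<\varepsilon<1/6$. For every sequence of algorithms with evolution time $T\le N^{1/6-\varepsilon}$, the output satisfies
\begin{equation}\label{eq:main}
 \liminf_{N\to\infty}\MSE(\widehat X)\ge(\E X^2)^2-q_*^2 .
\end{equation}
\end{theorem}

\subsection{Overlap below the spectral threshold}

\begin{theorem}[Centered priors]\label{thm:bbp}
Let Assumption~\ref{ass:prior} hold with $\E X=0$ and $\E X^2<1$, and fix $0<\varepsilon<1/6$. Suppose that $T\le N^{1/6-\varepsilon}$, or that $\E X^3=0$ and $T\le N^{1/4-\varepsilon}$. For all $\eta,A>0$, every algorithm with output $v\in[-1,1]^N$ satisfies
\[
 \Prob\big\{|\ip vx|\ge N^{1/2+\eta}\big\}\le C_{\pi,\varepsilon,\eta,A}\,N^{-A}.
\]
\end{theorem}

This applies to the sparse Rademacher prior. When that prior is sparse enough, the posterior mean has nontrivial accuracy at some signal strengths $\E X^2<1$~\cite{LM}. By a union bound, the conclusion also holds for the best output among polynomially many runs whose schedules are fixed in advance.

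\subsection{QAOA and annealing as a corollary}

Let the spins take values in a fixed finite subset of $\R$. Consider a cost $C_Y(\sigma)=\sigma^\top Y\sigma/2+R(\sigma)$, where $R$ does not depend on $Y$. For a finitely supported prior, the log-posterior has this form.

\begin{corollary}\label{cor:qaoa}
The bound \eqref{eq:main} holds for QAOA with cost $C_Y$ whenever its cost angles satisfy $\sum_j|\gamma_j|\le N^{1/6-\varepsilon}$. It also holds for annealing under $f(t)C_Y+K(t)$, with $|f|\le1$, for time at most $N^{1/6-\varepsilon}$. The initial state, mixers, schedule and post-processing may be arbitrary, provided they do not depend on $Y$.
\end{corollary}

\subsection{On sharpness}

The value in \eqref{eq:main} cannot be increased. If $\E X\ne0$ and $q_*=q_{\rm AMP}$, constant evolution time comes arbitrarily close to it (Proposition~\ref{prop:attain}). If $\E X=0$ and $\E X^2<1$, the zero estimator attains it.

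The time restriction cannot be relaxed to every polynomial. The procedure of Appendix~\ref{app:amp} reads all columns of $Y$ to inverse-polynomial accuracy in polynomial evolution time, after which an unrestricted driver can compute the posterior mean. In the hard phase, the least evolution time that improves on AMP is therefore $N^{\Theta(1)}$. We do not determine the exponent, and we make no claim about general quantum computation on an explicitly given matrix.

\section{Proof overview}

\subsection{Why the prior can be replaced}

A centered spike $u$ contributes the potential $\ip au\ip bu/N$ to $H_Y$. For a label unrelated to $u$, this potential is already of order one. A hybrid comparison with pure noise therefore fails after constant time. It also cannot locate the threshold, above which iteration does amplify such small overlaps.

We compare instead with a Gaussian spike having the same variances. Below the threshold, no estimator has overlap much larger than $\sqrt N$ with that spike (Section~\ref{sec:gaussian}). This applies to the label measured at any intermediate time. We may thus switch the potential off wherever an overlap exceeds $g\sqrt N$, with $g=N^\eta$, and the state barely changes.

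The truncated evolution depends weakly on each coordinate of the spike: each derivative costs a factor $Tg/\sqrt N$. Replacing all $N$ coordinates by variables with the same first two moments costs $N(Tg/\sqrt N)^3$, which gives the exponent $1/6$. Expanding to a high fixed order shows that large overlaps remain superpolynomially unlikely under the true prior. The truncation can then be removed under that prior as well (Section~\ref{sec:replace}).

\subsection{Why the spike can be centered}

If AMP has nontrivial accuracy, we write $x=m+u$, where $m$ is a posterior mean slightly more accurate than AMP. The matrix $mm^\top/N$ is then known, but the cross term $(mu^\top+um^\top)/N$ still carries information of order $N$. In Section~\ref{sec:center} we build $W$ from the same Gaussian vectors that define $m$, so that the cross term cancels up to a bounded Gaussian shift. The coordinates of $u$ remain exactly independent. The mean square of their variances is the derivative of $\Phi$, so stability of the fixed point places $u$ below its own spectral threshold.

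\section{Preliminaries}

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\norm\cdot$ for operator and Hilbert-space norms, and $\norm\cdot_{\rm F}$ for the Frobenius norm. Constants $c,C>0$ may depend on the fixed parameters of a statement. They never depend on $N$ or on the algorithm. A quantity is \emph{negligible} if it is at most $C_AN^{-A}$ for every $A$, with the same uniformity. We assume throughout that $N$ is large.

\subsection{Gaussian and convexity estimates}

The likelihood ratio of $W+\Delta$ with respect to a GOE matrix $W$ has second moment $\exp(N\norm\Delta_{\rm F}^2/2)$. By Cauchy--Schwarz, every function $f$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:shift}
 \E f(W+\Delta)\le e^{N\norm\Delta_{\rm F}^2/4}\big(\E f(W)\big)^{1/2}.
\end{equation}

We use the Sudakov--Fernique inequality with equal means~\cite{SF}: if two Gaussian processes have the same mean function, the one with larger increment variances has the larger expected maximum. We also use Gaussian concentration and Bernstein's inequality for Gaussian quadratic forms.

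Suppose that $\nu\propto e^{-U}$ and that $U(\xi)-\alpha|\xi|^2/2$ is convex. Then $\nu$ satisfies a logarithmic Sobolev inequality~\cite{BL}. In particular, for Lipschitz $\phi$ and $|v|\le1$,
\begin{equation}\label{eq:convex}
 \operatorname{Var}_\nu\phi\le\alpha^{-1}\E_\nu|\nabla\phi|^2,\qquad
 \nu\{|\ip v{\xi-\E_\nu\xi}|\ge g\}\le2e^{-\alpha g^2/2}.
\end{equation}

\subsection{The scalar channel}\label{sec:scalar}

Suppose we observe $y_s=c_sX+Z_s$, with independent standard Gaussians $Z_s$. The posterior of $X$ is proportional to $e^{hX-\gamma X^2/2}\pi(\mathrm dX)$, where $h=\sum_sc_sy_s$ and $\gamma=\sum_sc_s^2$. The posterior mean has second moment $\Phi(\gamma)$. It is globally Lipschitz in $(h,\gamma)$, because its derivatives are covariances of bounded variables. The posterior variance is positive and at most $B^2$. Finally, $\Phi$ is continuously differentiable, and by~\cite{GWSV},
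\begin{equation}\label{eq:derivative}
 \Phi'(\gamma)=\E\big[\operatorname{Var}(X\mid\gamma X+\sqrt\gamma\,Z)^2\big]>0 .
\end{equation}

\section{A Gaussian spike below its spectral threshold}\label{sec:gaussian}

The estimate in this section has no computational restriction. We first prove a spectral gap and then use it to compare the posterior with a strongly log-concave measure.

Fix $L>0$ and $\kappa<1$. Let $\Sigma$ be positive definite, with
\begin{equation}\label{eq:subcritical}
 \norm\Sigma\le L,\qquad \tr\Sigma^2\le\kappa N .
\end{equation}
In this section $\xi\sim\mathcal N(0,\Sigma)$ and $Y=\xi\xi^\top/N+W$. Put
\[
 M=\Sigma^{-1}+\frac{\tr\Sigma}{N}I-Y .
\]

\begin{lemma}[Spectral gap]\label{lem:gap}
There is $c_0=c_0(L,\kappa)>0$ such that $\Prob\{M\succeq c_0I\}\ge1-Ce^{-cN}$.
\end{lemma}

\begin{proof}
Choose $0<\beta<1/L$ with $\kappa'=\kappa/(1-\beta L)<1$, and let $\Sigma_\beta=(\Sigma^{-1}-\beta I)^{-1}$. Then $\Sigma_\beta\preceq\Sigma/(1-\beta L)$ and $\Sigma_\beta=\Sigma+\beta\Sigma\Sigma_\beta$. Hence
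\[
 \tr(\Sigma\Sigma_\beta)\le\kappa'N,\qquad \tr\Sigma_\beta\le\tr\Sigma+\beta\kappa'N .
\]
Bernstein's inequality gives $\xi^\top\Sigma_\beta\xi\le(1+\kappa')N/2$, except with probability $e^{-cN}$. Fix such a $\xi$. The matrix $Q=\Sigma_\beta^{-1}-\xi\xi^\top/N$ is then positive definite, and the Sherman--Morrison formula gives
\[
 \tr Q^{-1}=\tr\Sigma_\beta+\frac{\xi^\top\Sigma_\beta^2\xi/N}{1-\xi^\top\Sigma_\beta\xi/N}
 \le\tr\Sigma+\beta\kappa'N+C .
\]

Let $h\sim\mathcal N(0,I_N)$. Between unit vectors with inner product $r$, the process $w^\top Ww$ has increment variance $4(1-r^2)/N$. This is at most $8(1-r)/N$, the increment variance of $2\ip hw/\sqrt N$. By Sudakov--Fernique,
\[
 \E_W\lambda_{\max}(W-Q)\le\E_h\max_{w\in\R^N}\Big\{\frac{2\ip hw}{\sqrt N}-w^\top Qw\Big\}=\frac{\tr Q^{-1}}N .
\]
Since $M=(\beta+\tr\Sigma/N)I-(W-Q)$, we obtain $\E_W\lambda_{\min}(M)\ge\beta(1-\kappa')-C/N$. This eigenvalue is a $\sqrt{2/N}$-Lipschitz function of the standard Gaussians that generate $W$. Concentration proves the claim with $c_0=\beta(1-\kappa')/2$.
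\end{proof}

\begin{proposition}[No estimator finds a Gaussian spike]\label{prop:gaussian}
Assume \eqref{eq:subcritical}. Let $v$ be any randomized function of $Y$ with $|v|\le1$. For all $g>0$,
\[
 \Prob\{|\ip v\xi|\ge g\}\le4e^{-cg^2}+Ce^{-cN}.
\]
\end{proposition}

\begin{proof}
Write $r(\xi)=|\xi|^2-\tr\Sigma$. The likelihood of $\xi$ is proportional to $\exp(\xi^\top Y\xi/2-|\xi|^4/(4N))$. Completing the square in $|\xi|^2$, we find that the posterior is
\[
 \nu(\mathrm d\xi)\propto\exp\Big(-\frac12\xi^\top M\xi-\frac{r(\xi)^2}{4N}\Big)\dd\xi .
\]
Let $\mathcal A=\{r\ge-c_0N/2\}$ and $\mathcal A'=\{r\ge-c_0N/4\}$. The mean of $1-\nu(\mathcal A')$ is $\Prob\{\xi\notin\mathcal A'\}\le e^{-cN}$. By Markov's inequality and Lemma~\ref{lem:gap}, except with probability $Ce^{-cN}$ we have both $\nu(\mathcal A')\ge1/2$ and $M\succeq c_0I$. Fix such a $Y$.

Let $f(r)=r^2/(4N)$ for $r\ge-c_0N/2$, and continue $f$ by its tangent line below that point. Then $f$ is convex and $f'\ge-c_0/4$. Thus $f(r)+c_0r/4$ is convex and nondecreasing, and so $f(r(\xi))+c_0|\xi|^2/4$ is convex in $\xi$. The even measure
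\[
 \widetilde\nu(\mathrm d\xi)\propto\exp\big(-\tfrac12\xi^\top M\xi-f(r(\xi))\big)\dd\xi
\]
therefore satisfies \eqref{eq:convex} with $\alpha=c_0/2$. Moreover, $\nu$ and $\widetilde\nu$ agree after conditioning on $\mathcal A$. In particular $\widetilde\nu(\mathcal A\setminus\mathcal A')\le\widetilde\nu(\mathcal A')$.

Let $\phi$ be zero outside $\mathcal A$, one on $\mathcal A'$, and affine in $r$ between them. On $\mathcal A\setminus\mathcal A'$ we have $|\xi|^2\le LN$, so $|\nabla\phi|^2\le C/N$. The Poincar\'e inequality gives
\[
 \widetilde\nu(\mathcal A')\,\widetilde\nu(\mathcal A^c)\le\operatorname{Var}_{\widetilde\nu}\phi
 \le\frac CN\,\widetilde\nu(\mathcal A\setminus\mathcal A')\le\frac CN\,\widetilde\nu(\mathcal A').
\]
Hence $\widetilde\nu(\mathcal A)\ge1/2$. For every fixed $v$ with $|v|\le1$, it follows that
\[
 \nu\big(\mathcal A\cap\{|\ip v\xi|\ge g\}\big)\le2\,\widetilde\nu\{|\ip v\xi|\ge g\}\le4e^{-c_0g^2/4}.
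\]
Given $Y$, the estimator is independent of $\xi$. Averaging and adding $\Prob\{\xi\notin\mathcal A\}$ completes the proof.
\end{proof}

\section{Replacing the prior in a quantum evolution}\label{sec:replace}

We now transfer Proposition~\ref{prop:gaussian} to bounded spikes. The statement allows a known background matrix and nonuniform noise, because both arise in Section~\ref{sec:center}.

\begin{proposition}[Centered spikes]\label{prop:centered}
Fix $B>0$, $0<\tau\le1$, $\kappa<1$, $0<\varepsilon<1/6$ and $0<\eta\le\varepsilon/2$. Let $u$ have independent centered coordinates with $|u_i|\le2B$ and variances $\sigma_i^2>0$. Let $Y_0$ and $D$ be deterministic symmetric matrices such that $\tau I\preceq D\preceq I$ and
\[
 \tr\Sigma^2\le\kappa N,\qquad\text{where }\Sigma=D^{-1}\diag(\sigma_i^2)D^{-1}.
\]
Put $j=3$, or $j=4$ if every $\E u_i^3$ vanishes. Run an algorithm with evolution time at most $T=N^{1/2-1/j-\varepsilon}$ on
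\begin{equation}\label{eq:centered}
 Y=Y_0+\frac{uu^\top}N+DWD ,
\end{equation}
where $W$ is an independent GOE matrix. If its output is $v\in[-1,1]^N$, then $\Prob\{|\ip vu|\ge N^{1/2+\eta}\}$ is negligible. The constants depend only on $B,\tau,\kappa,\varepsilon,\eta$.
\end{proposition}

\subsection{The truncated evolution}

Set $g=N^\eta$. Fix a smooth $\chi:\R\to[0,1]$ that equals one on $[-1/2,1/2]$ and vanishes outside $(-1,1)$. Each label $z$ determines three vectors $a,b,v\in[-1,1]^N$. For an arbitrary $u\in\R^N$, define the multiplication operators
\[
 V_u=\frac{\ip au\ip bu}N,\qquad
 \varphi_u=1-\prod_{w\in(a,b,v)}\chi\Big(\frac{\ip wu}{g\sqrt N}\Big),\qquad
 \widetilde V_u=(1-\varphi_u)V_u .
\]
On input \eqref{eq:centered}, we have $H_Y=H_{Y_0+DWD}+V_u$. Let $\psi_t$ be the resulting state. Let $\widetilde\psi_t$ be the state obtained when $V_u$ is replaced by $\widetilde V_u$. Define
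\[
 p_t(u)=\E_W\ip{\psi_t}{\varphi_u\psi_t},\qquad
 \widetilde p_t(u)=\E_W\ip{\widetilde\psi_t}{\varphi_u\widetilde\psi_t}.
\]

\begin{lemma}[Two-sided hybrid bound]\label{lem:hybrid}
For every finite measure $\mu$ on $\{|u|\le N\}$,
\[
 \sup_t\int p_t\dd\mu\le(1+TN^2)^2\sup_t\int\widetilde p_t\dd\mu .
\]
The same inequality holds with $p$ and $\widetilde p$ exchanged.
\end{lemma}

\begin{proof}
The two generators differ by $\theta(t)\varphi_uV_u$. We have $\norm{V_u}\le|u|^2\le N^2$ and $0\le\varphi_u\le1$. Duhamel's formula and unitarity give
\[
 \norm{\psi_t-\widetilde\psi_t}\le N^2\int_0^t|\theta(s)|\,\norm{\varphi_u^{1/2}\widetilde\psi_s}\dd s .
\]
Also $\norm{\varphi_u^{1/2}\psi_t}\le\norm{\varphi_u^{1/2}\widetilde\psi_t}+\norm{\psi_t-\widetilde\psi_t}$. Take the $L^2$ norm over $(u,W)$ and apply Minkowski's inequality. Duhamel's formula also holds with the two evolutions exchanged, which proves the second assertion.
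\end{proof}

\begin{lemma}[Dependence on the coordinates]\label{lem:smooth}
Let $\rho=Tg/\sqrt N$. For every multi-index $\alpha$, all $t\in[0,1]$ and all $u\in\R^N$,
\[
 |\partial^\alpha\widetilde p_t(u)|\le C_{|\alpha|}\,\rho^{|\alpha|}.
\]
\end{lemma}

\begin{proof}
Both $1-\varphi_u$ and $\widetilde V_u/g^2$ are fixed smooth compactly supported functions of the three numbers $\ip wu/(g\sqrt N)$. The derivative of each of these numbers in $u_i$ has absolute value at most $1/(g\sqrt N)$. Since $T,g\ge1$, every multi-index $\beta\ne0$ satisfies
\[
 \norm{\partial^\beta\varphi_u}\le C\rho^{|\beta|},\qquad
 T\norm{\partial^\beta\widetilde V_u}\le CTg^2(g\sqrt N)^{-|\beta|}\le C\rho^{|\beta|}.
\]
No other part of the generator depends on $u$. Differentiating the evolution equation and applying Duhamel's formula gives, for $\alpha\ne0$,
\[
 \sup_t\norm{\partial^\alpha\widetilde\psi_t}\le\sum_{0\ne\beta\le\alpha}\binom\alpha\beta\,
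 T\norm{\partial^\beta\widetilde V_u}\,\sup_t\norm{\partial^{\alpha-\beta}\widetilde\psi_t}.
\]
Induction on $|\alpha|$ yields $\norm{\partial^\alpha\widetilde\psi_t}\le C_{|\alpha|}\rho^{|\alpha|}$, uniformly in $W$, $Y_0$ and the driver. The product rule now proves the lemma.
\end{proof}

\subsection{Lindeberg replacement to high order}

Let $\pi_i$ be the law of $u_i$, and let $\nu_i=\mathcal N(0,\sigma_i^2)$. For $J\subseteq[N]$, let $\mu_J$ be the product law with factor $\pi_i$ for $i\in J$ and factor $\nu_i$ otherwise.

\begin{lemma}[A bounded number of non-Gaussian coordinates]\label{lem:few}
For each fixed $\ell$, the quantity $\max_{|J|\le\ell}\sup_t\int\widetilde p_t\dd\mu_J$ is negligible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hybrid} it is enough to treat $p_t$, because $\mu_J\{|u|>N\}$ is negligible. Measure the untruncated state at time $t$. Then $p_t(u)$ is at most the probability that one of the three measured vectors $w$ satisfies $|\ip wu|\ge g\sqrt N/2$.

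First let the spike be $\xi\sim\mu_\varnothing$. The matrix $D^{-1}(Y-Y_0)D^{-1}$ is the model of Section~\ref{sec:gaussian} with spike $D^{-1}\xi\sim\mathcal N(0,\Sigma)$, and $\norm\Sigma\le4B^2/\tau^2$. Each measured $w$ is a randomized function of this matrix. Since $\ip w\xi=\ip{Dw}{D^{-1}\xi}$ and $|Dw|\le\sqrt N$, Proposition~\ref{prop:gaussian} gives
\begin{equation}\label{eq:gausstail}
 \Prob\Big\{\max_w|\ip w\xi|\ge g\sqrt N/4\Big\}\le Ce^{-cg^2}.
\end{equation}

Now couple $u\sim\mu_J$ with $\xi$ so that they agree outside $J$. Outside an event of negligible probability, $\max_i|\xi_i|\le\log N$. In that case
\[
 |\ip w{u-\xi}|\le C\log N,\qquad
 \sqrt N\,\Big\lVert D^{-1}\frac{uu^\top-\xi\xi^\top}ND^{-1}\Big\rVert_{\rm F}\le C\log^2N .
\]
By the first bound, $|\ip wu|\ge g\sqrt N/2$ implies the event in \eqref{eq:gausstail}. By the second, changing the spike from $\xi$ to $u$ shifts $W$ by a matrix $\Delta$ with $N\norm\Delta_{\rm F}^2\le C\log^4N$. Apply \eqref{eq:shift} conditionally on $(u,\xi)$, and then Jensen's inequality. This bounds $\int p_t\dd\mu_J$ by a negligible term plus $C\exp(C\log^4N-cN^{2\eta}/2)$.
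\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:centered}]
Let $\delta_i=\pi_i-\nu_i$ and $\delta_I=\bigotimes_{i\in I}\delta_i$. Fix an integer $\ell\ge1$. Expand $\bigotimes_i(\nu_i+\delta_i)$ over subsets of $[N]$, and group the subsets of size at least $\ell$ by their $\ell$ smallest elements. This gives
\begin{equation}\label{eq:expansion}
 \mu_{[N]}=\sum_{|I|<\ell}\delta_I\otimes\bigotimes_{i\notin I}\nu_i
 +\sum_{|I|=\ell}\delta_I\otimes\bigotimes_{\substack{i\notin I\\ i<\max I}}\nu_i\otimes\bigotimes_{i>\max I}\pi_i .
\end{equation}
The first sum is a signed sum of at most $(2N)^\ell$ laws $\mu_J$ with $|J|<\ell$. By Lemma~\ref{lem:few}, the integral of $\widetilde p_t$ against it is negligible.

Each $\delta_i$ annihilates polynomials of degree less than $j$, and $\pi_i$ and $\nu_i$ have bounded absolute moments of order $j$. Taylor's theorem gives $|\int f\dd\delta_i|\le C\sup|f^{(j)}|$. Apply this in each coordinate of $I$ and use Lemma~\ref{lem:smooth}. Every term of the second sum in \eqref{eq:expansion} then contributes at most $C_\ell\rho^{j\ell}$. Their total is at most
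\[
 C_\ell(N\rho^j)^\ell=C_\ell N^{-j(\varepsilon-\eta)\ell}\le C_\ell N^{-\varepsilon\ell}.
\]
Since $\ell$ is arbitrary, $\sup_t\int\widetilde p_t\dd\mu_{[N]}$ is negligible. The law $\mu_{[N]}$ is supported on $\{|u|\le N\}$, so Lemma~\ref{lem:hybrid} shows that $\int p_1\dd\mu_{[N]}$ is negligible too. Finally, $\varphi_u=1$ on every label with $|\ip vu|\ge g\sqrt N$.
\end{proof}

\section{Centering at the AMP fixed point}\label{sec:center}

The goal of this section is the following reduction, which does not involve the algorithm. We choose a deterministic schedule of Gaussian observations, assemble a GOE matrix from their noise, and bound what remains of the cross term.

\begin{proposition}[Reduction to a centered spike]\label{prop:centering}
Let $q>0$ satisfy $\Phi(q)<q$. There are constants $\tau,\kappa\in(0,1)$, a realization of \eqref{eq:model}, and a $\sigma$-field $\mathcal G$ with the following properties. Write $m=\E[x\mid\mathcal G]$ and $u=x-m$.
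\begin{enumerate}
\item[(a)] Given $\mathcal G$, the coordinates of $u$ are independent and centered, with variances $\sigma_i^2>0$. Also $\limsup_N\E|m|^4/N^2\le q^2$.
\item[(b)] With probability tending to one,
\begin{equation}\label{eq:reduction}
 Y=Y_0+\frac{uu^\top}N+DW'D+E .
\end{equation}
Here $Y_0$ and $D$ are $\mathcal G$-measurable, $\tau I\preceq D\preceq I$, and $W'$ is GOE and independent of $(\mathcal G,x)$. The symmetric matrix $E$ is determined by $(\mathcal G,x)$, and $\sqrt N\,\E\norm E_{\rm F}\le C$.
\item[(c)] With probability tending to one, $\Sigma=D^{-1}\diag(\sigma_i^2)D^{-1}$ satisfies $\tr\Sigma^2\le\kappa N$.
\end{enumerate}
\end{proposition}

\subsection{A schedule with geometrically decreasing increments}

Choose $\omega\in(0,1)$ with $\omega^{-4}\Phi(q)<q$, and put $\tau=\sqrt{1-\omega^2}$. Let $G(\gamma)=\gamma-\omega^{-4}\Phi(\gamma)$. By Sard's theorem, $G$ has a regular value $\delta\in(0,G(q))$. Since $G<\delta$ on $[0,\delta]$, the smallest solution $\bar\gamma$ of $G=\delta$ lies in $(\delta,q)$. At this first crossing $G'\ge0$, and regularity makes the inequality strict. Together with \eqref{eq:derivative}, this gives
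\begin{equation}\label{eq:stable}
 0<\omega^{-4}\Phi'(\bar\gamma)<1,\qquad\Phi(\bar\gamma)<q .
\end{equation}
Define
\[
 \gamma_0=c_0^2=\delta,\qquad\gamma_s=\delta+\omega^{-4}\Phi(\gamma_{s-1}),\qquad c_s=\sqrt{\gamma_s-\gamma_{s-1}}\quad(s\ge1).
\]
The sequence $\gamma_s$ increases strictly to $\bar\gamma$. By the mean value theorem, $c_{s+1}^2/c_s^2\to\omega^{-4}\Phi'(\bar\gamma)$. Hence
\begin{equation}\label{eq:geometric}
 c_s\le Ce^{-cs},\qquad c_{s-1}\le Cc_s .
\end{equation}

Let $k=\lceil\log^2N\rceil$. Take independent standard Gaussian vectors $\zeta_0,\dots,\zeta_k$, independent of $x$, and set
\[
 y_s=c_sx+\zeta_s,\qquad m_s=\E[x\mid y_0,\dots,y_s],\qquad m_{-1}=0 .
\]
For $1\le s\le k+1$, let $d_s=m_{s-1}-m_{s-2}$. Its coordinates are independent and identically distributed. Orthogonality of martingale increments and the definition of $\gamma_s$ give the first relation below. For $s\ge2$, the second follows from the Lipschitz property in Section~\ref{sec:scalar} and from \eqref{eq:geometric}. For $s=1$ it follows from boundedness. Thus
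\begin{equation}\label{eq:increments}
 \E d_{s,i}^2=\omega^4c_s^2,\qquad|d_{s,i}|\le Cc_s(1+|\zeta_{s-1,i}|).
\end{equation}
By Chebyshev's inequality and a union bound, the event
\[
 \mathcal E=\{|d_s|\le\omega c_s\sqrt N\text{ for all }1\le s\le k\}
\]
has probability at least $1-Ck/N$.

We orthogonalize these increments. Start with $P_0=0$, and for $1\le s\le k$ set
\[
 r_s=(I-P_{s-1})d_s,\qquad e_s=r_s/|r_s|,\qquad P_s=P_{s-1}+e_se_s^\top .
\]
If $r_s=0$, choose a unit vector $e_s$ in the kernel of $P_{s-1}$ by a fixed measurable rule. The objects $r_s,e_s,P_s$ are functions of $y_0,\dots,y_{s-1}$. Write $P=P_k$ and $D=I-(1-\tau)P$.

\subsection{Assembling the noise from exact Gaussian vectors}

Write $P_s^\perp=I-P_s$, and define the linear map
\[
 \mathcal L_s(z)=e_s(P_s^\perp z)^\top+(P_s^\perp z)e_s^\top+\sqrt2\,\ip{e_s}z\,e_se_s^\top .
\]
Take standard Gaussian vectors $\zeta_1',\dots,\zeta_k'$ and GOE matrices $W',W''$, independent of each other and of everything above. Put
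\[
 \alpha_s=\min\Big\{1,\frac{|r_s|}{\omega c_s\sqrt N}\Big\},\qquad
 z_s=\alpha_s\zeta_s+\sqrt{1-\alpha_s^2}\,\zeta_s' .
\]

\begin{lemma}[Exact law]\label{lem:assembly}
The following matrix is GOE and independent of $x$:
\begin{equation}\label{eq:assembly}
 W=\frac\omega{\sqrt N}\sum_{s=1}^k\mathcal L_s(z_s)+\tau\omega PW''P+DW'D .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal F_s$ be generated by $x$ and by the vectors $\zeta_l,\zeta_l'$ with $l\le s$. Then $e_s$ and $\alpha_s$ are $\mathcal F_{s-1}$-measurable, and $z_s$ is standard Gaussian given $\mathcal F_{s-1}$. Let $V,V'$ be two further independent GOE matrices.

Condition on $\mathcal F_k$, and use an orthonormal basis adapted to $P$. The sum of the last two terms of \eqref{eq:assembly} has independent centered Gaussian entries, up to symmetry. Relative to GOE, their variances are $1$ on the $P^\perp P^\perp$ block, $\tau^2$ on the mixed block, and $\tau^2\omega^2+\tau^4=\tau^2$ on the $PP$ block. We may therefore replace that sum by $\omega P_k^\perp VP_k^\perp+\tau V'$.

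Next condition on $\mathcal F_{s-1}$. The matrix $N^{-1/2}\mathcal L_s(z_s)$ has variance $2/N$ in position $(e_s,e_s)$. It has independent entries of variance $1/N$ between $e_s$ and an orthonormal basis of the range of $P_s^\perp$, and no other entries. Thus $N^{-1/2}\mathcal L_s(z_s)+P_s^\perp VP_s^\perp$ has the conditional law of $P_{s-1}^\perp VP_{s-1}^\perp$. The earlier summands are $\mathcal F_{s-1}$-measurable, so we can make this replacement successively for $s=k,\dots,1$. Given $\mathcal F_0$, we arrive at $\omega V+\tau V'$, which is GOE.
\end{proof}

\subsection{Cancellation of the cross term}

\begin{proof}[Proof of Proposition~\ref{prop:centering}]
Use the matrix \eqref{eq:assembly} in \eqref{eq:model}. Let $\mathcal G$ be generated by $y_0,\dots,y_k$, the vectors $\zeta_s'$, and $W''$. Then $m=m_k$, and the posterior of $x$ is a product of scalar posteriors. Averages of bounded independent variables concentrate, so \eqref{eq:derivative} gives
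\begin{equation}\label{eq:lln}
 \frac{|m|^2}N\to\Phi(\bar\gamma),\qquad\frac1N\sum_i\sigma_i^4\to\Phi'(\bar\gamma)
\end{equation}
in probability. With \eqref{eq:stable} and bounded convergence, the first limit proves (a). The matrix $\Sigma-\diag(\sigma_i^2)$ has rank at most $2k$ and bounded norm. Hence $\tr\Sigma^2=\sum_i\sigma_i^4+O(k)$. The second limit proves (c) for any $\kappa\in(\Phi'(\bar\gamma),1)$.

For (b), write $\zeta_s=(y_s-c_sm)-c_su$. Then $z_s=\bar z_s-\alpha_sc_su$, where $\bar z_s$ is $\mathcal G$-measurable. On $\mathcal E$ we have $\omega\alpha_sc_s/\sqrt N=|r_s|/N$. Thus \eqref{eq:reduction} holds on $\mathcal E$ with
\[
 Y_0=\frac{mm^\top}N+\frac\omega{\sqrt N}\sum_{s=1}^k\mathcal L_s(\bar z_s)+\tau\omega PW''P,\qquad
 NE=mu^\top+um^\top-\sum_{s=1}^k|r_s|\,\mathcal L_s(u).
\]

It remains to bound $E$. Let $R_s=e_su^\top+ue_s^\top-\mathcal L_s(u)$. Then
\[
 \norm{R_s}_{\rm F}^2=2|P_{s-1}u|^2+(2-\sqrt2)^2\ip{e_s}u^2\le2|P_su|^2 .
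\]
Since $m=\sum_{s=1}^{k+1}d_s$ and $|r_s|e_s=r_s$, we can write
\[
 NE=hu^\top+uh^\top+\sum_{s=1}^k|r_s|R_s,\qquad
 h=m-\sum_{s=1}^kr_s=d_{k+1}+\sum_{s=2}^kP_{s-1}d_s .
\]
Using $|u|\le2B\sqrt N$ and $|r_s|\le|d_s|$, we obtain
\begin{equation}\label{eq:error}
 \sqrt N\norm E_{\rm F}\le4B|d_{k+1}|+4B\sum_{s=2}^k|P_{s-1}d_s|+\sqrt2\sum_{s=1}^k\frac{|d_s|}{\sqrt N}\,|P_su| .
\end{equation}

We bound the three terms in expectation. First, $\E|d_{k+1}|\le\sqrt N\,c_{k+1}$, which tends to zero by \eqref{eq:geometric} and the choice of $k$. Second, condition on $y_0,\dots,y_{s-2}$. This fixes $P_{s-1}$, while the coordinates of $d_s$ are independent and centered, with variances at most $Cc_s^2$ by \eqref{eq:increments}. Hence $\E|P_{s-1}d_s|^2\le Csc_s^2$. Third, conditioning on $\mathcal G$ gives $\E|P_su|^2\le B^2s$, and we have $\E|d_s|^2\le Nc_s^2$. By Cauchy--Schwarz, the expectation of \eqref{eq:error} is at most $o(1)+C\sum_{s\ge1}\sqrt s\,c_s$. This is bounded by \eqref{eq:geometric}.
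\end{proof}

\section{The estimation bound and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Symmetrizing $\widehat X$ and clipping its entries to $[-B^2,B^2]$ do not increase its error, so assume both have been done. Let $v$ be a uniformly random row of $\widehat X/B^2$. This is the output of an algorithm with the same evolution time, and $v\in[-1,1]^N$.

Fix $q>0$ with $\Phi(q)<q$, and apply Proposition~\ref{prop:centering}. Let $\mathcal B$ be the event $|\ip vu|\ge N^{(1+\varepsilon)/2}$. First run the algorithm on $Y^\circ=Y_0+uu^\top/N+DW'D$, and denote the resulting probability by $\Prob^\circ$. Given $\mathcal G$, on the event in part (c), Proposition~\ref{prop:centered} applies with uniform constants. Therefore $\Prob^\circ(\mathcal B)\to0$.

Given $(\mathcal G,x)$, passing from $Y^\circ$ to $Y^\circ+E$ shifts $W'$ by $D^{-1}ED^{-1}$. For every $R>0$, part (b), Markov's inequality and \eqref{eq:shift} give
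\[
 \Prob(\mathcal B)\le o(1)+\frac CR+e^{R^2/(4\tau^4)}\,\Prob^\circ(\mathcal B)^{1/2}.
\]
Let $N\to\infty$ and then $R\to\infty$. We obtain $\Prob(\mathcal B)\to0$ on the true input. Since $|\ip vu|\le2BN$, it follows that $\E|\ip vu|=o(N)$.

By symmetry of $\widehat X$, we have $\ip{\widehat X}{xx^\top-mm^\top}=(x+m)^\top\widehat Xu$. Consequently
\[
 \E\big|\ip{\widehat X}{xx^\top-mm^\top}\big|\le2B^3N\,\E|\ip vu|=o(N^2).
\]
Finally,
\[
 \norm{\widehat X-xx^\top}_{\rm F}^2=|x|^4-|m|^4+\norm{\widehat X-mm^\top}_{\rm F}^2-2\ip{\widehat X}{xx^\top-mm^\top}.
\]
Take expectations and divide by $N^2$. Part (a) gives $\liminf\MSE(\widehat X)\ge(\E X^2)^2-q^2$. Taking the infimum over the admissible $q$ proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bbp}]
We may assume $\eta\le\varepsilon/2$. Apply Proposition~\ref{prop:centered} with $u=x$, $Y_0=0$, $D=I$ and $\kappa=(\E X^2)^2$.
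\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qaoa}]
Let $B'$ bound the absolute spin values, and take $a=b=\sigma/B'$. Include $R$ and the mixers in the driver. The evolution time is then at most $B'^2N^{1/6-\varepsilon}/2$. Theorem~\ref{thm:main} applies with $\varepsilon/2$.
\end{proof}

\section{Open questions}

\paragraph{The exponent.}
Is evolution time $N^{1-o(1)}$ necessary to improve on AMP? Lemma~\ref{lem:smooth} holds for each fixed noise matrix. It therefore ignores the extent to which the noise masks a change in one coordinate of the spike.

\paragraph{Queries of unlimited precision.}
Does \eqref{eq:main} hold for $N^c$ queries in the model of~\cite{Childs,Augustino}, for some $c>0$? There a phase with an arbitrarily large angle counts as one query. Our truncation controls the overlap of each query vector. Large angles would seem to require control of their whole span.

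\paragraph{Angles chosen from the instance.}
Our theorems cover parameter tuning only when the runs used for tuning are charged to $T$, or through the union bound after Theorem~\ref{thm:bbp}. Can QAOA of small polynomial depth improve on AMP if its angles are optimized with full knowledge of $Y$?

\appendix
\section{AMP in the evolution-time model}\label{app:amp}

\begin{proposition}\label{prop:attain}
Suppose $\E X\ne0$. For every $\delta>0$ there is an algorithm, with evolution time independent of $N$, that satisfies $\limsup\MSE\le(\E X^2)^2-q_{\rm AMP}^2+\delta$.
\end{proposition}

\begin{proof}
We estimate $Yb$, for a stored vector $b\in[-1,1]^N$, by Jordan's gradient method~\cite{Jordan}. Prepare the unit vector $\prod_i\cos(\pi a_i/2)\mathbf 1_{\{|a_i|\le1\}}$ in $L^2(\R^N)$, where $\pi$ now denotes the usual constant. Apply the phase $e^{i\theta a^\top Yb}$ and measure the momentum. The outcome is $\theta Yb+\zeta$, where $\E\zeta_i^2=\pi^2/4$. Evolution time $\theta$ thus gives $Yb$ with mean squared error $O(N/\theta^2)$.

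Bayes AMP starts from the constant vector $\E x$ and uses one such product per iteration. Its denoisers take values in $[-B,B]$ and have bounded first and second derivatives. With probability tending to one, $\norm Y\le B^2+3$. On that event, the iterate after $t$ steps is a Lipschitz function of the errors in the products, with a constant independent of $N$. Choose $t$ so that state evolution is within $\delta/2$ of its limiting error, and then choose $\theta$ large.
\end{proof}

\end{document}
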